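# Deterministic Minimum Cut with a Near-Linear Number of Cut Queries

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm that finds all global minimum cuts of an $n$-vertex undirected graph with arbitrary nonnegative real weights using $O(n\log^{11}n)$ cut queries. For simple graphs, we find a minimum cut with $O(n\log^6 n)$ queries in polynomial time. The best previous deterministic bound in both settings was $\tilde O(n^{3/2})$. Since $\Omega(n)$ queries are necessary, this determines the deterministic cut-query complexity of minimum cut up to logarithmic factors.

## 1. Introduction

An unknown graph on a known $n$-element set $V$ gives each pair of vertices a weight $w(xy)\ge0$. A *cut query* submits a set $S\subseteq V$ and receives the total weight $c(S)$ of the pairs with exactly one end in $S$. The goal is to compute
$$\lambda=\min_{\emptyset\ne S\subsetneq V}c(S)$$
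and a set attaining it. Only queries are counted.

### Previous results

Randomized algorithms need only $\tilde O(n)$ queries. Rubinstein, Schramm and Weinberg [RSW] proved this for simple graphs, and Mukhopadhyay and Nanongkai [MN] for weighted graphs. Apers et al. [AEG+] improved the bound for simple graphs to $O(n)$.

Whether such bounds can be achieved deterministically was asked in [RSW, AEG+] and again in [ASW, KM]. The known deterministic lower bounds are linear: $\Omega(n)$ for simple graphs ([HMT]; see [ASW]), and $2n-2$ for weighted graphs for infinitely many $n$ [LLSZ]. The deterministic upper bounds are as follows.

| Reference | Graphs | Queries |
|---|---|---|
| Grebinski and Kucherov [GK] | simple | $O(n^2/\log n)$ |
| Anand, Saranurak and Wang [ASW] | simple | $\tilde O(n^{5/3})$ |
| Kenneth-Mordoch [KM], October 2026 | simple | $O(n^{3/2}\log^2 n)$ |
| Lee [Lee], November 2026 | weighted | $O(n^{3/2}\log^3 n\,(\log\log n)^2)$ |

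### New results

**Theorem 1.** There is a deterministic algorithm that finds $\lambda$ and every minimum cut of a graph with nonnegative real weights using $O(n\log^{11}n)$ cut queries. If $\lambda=0$, it returns the connected components.

**Theorem 2.** There is a deterministic polynomial-time algorithm that finds a minimum cut of a simple graph using $O(n\log^6 n)$ cut queries.

As in [Lee], Theorem 1 places no limit on computation between queries.

### Approach and credit

We start from the idea behind the hypergraph connectivity algorithm of Beideman, Chandrasekaran, Mukhopadhyay and Nanongkai [BCMN], which builds on Kawarabayashi and Thorup [KT] and Saranurak [Sar]. A minimum cut splits each cluster of an expander decomposition very unevenly. After low-degree vertices are trimmed, only a few vertices remain on the minority side, and these can be handled separately.

We observe that the clusters need not be expanders in the input graph. It is enough that they expand in an explicit auxiliary graph in which the input's minimum cuts are light. Section 3 builds such a decomposition from $O(\log n)$ crude samples. Its analysis adapts the entropy potential of the cut-matching game of Khandekar, Khot, Orecchia and Vishnoi [KKOV].

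For simple graphs, a greedy subgraph serves as a sample, and trimming and shaving give Theorem 2. For weighted graphs, the edges we can find may be too light. The main new tool, in Section 6, is a sampler whose edges are virtual, each backed by a star of real edges. It uses the unevenness of minimum cuts in one decomposition to construct a decomposition that is twice as good.

Lee [Lee] also repeatedly halves a quality guarantee that concerns only minimum cuts. Halving quality $\alpha$ costs $\tilde O(n\alpha)$ queries there. Our halving step costs $\tilde O(n)$ queries whatever the current quality, so we can start from the trivial decomposition.

The last step follows Karger's two-respecting tree method [Kar], as developed in [MN, GMW, Lee]. We include a proof of the version we need. Apart from textbook facts, the only external result used is the Leighton–Rao algorithm, for the running time in Theorem 2.

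## 2. Preliminaries

Let $n\ge2$ and $\ell=\lceil\log_2n\rceil$. A query to a contracted graph is a query to the original graph. After contractions, $n$ remains an upper bound on the number of vertices.

A *cut* is a nonempty proper subset of $V$. A set $S$ *splits* $T$ if $T$ meets both $S$ and its complement. Let $\partial S$ be the set of pairs split by $S$, so that $c(S)=w(\partial S)$. Sets of pairs may include pairs of weight zero.

For a set $Q$ of pairs, $d_Q(x)$ is the weight of the pairs of $Q$ at $x$. For a weight function $M$ on pairs, $d_M(x)$ is the degree of $x$ and $\|M\|$ is the total weight. Functions extend to sets by summation. Given a partition $\mathcal P$ of $V$ and vertex weights $d$, the *minority volume* of $S$ is
$$\operatorname{mv}_{\mathcal P,d}(S)=\sum_{C\in\mathcal P}\min\{d(C\cap S),\,d(C\setminus S)\}.$$

We use three primitives.

* **(Q1)** For disjoint $X,Y$, three queries give the weight between them: $w(X,Y)=\frac12(c(X)+c(Y)-c(X\cup Y))$. In particular, for any known $Q$, all degrees $d_Q(x)$ cost $O(n)$ queries.
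* **(Q2)** For pairwise disjoint $X,T_1,\dots,T_k$ with $k\le n$, we can find $j$ with $w(X,T_j)\ge\frac1k\sum_iw(X,T_i)$ using $O(\ell)$ queries. Repeatedly keep the half of the list with the larger average.
* **(Q3)** Given a vertex $x$, a list of other vertices and $\theta>0$, binary search finds the shortest prefix $J$ with $w(x,J)\ge\theta$, or reports that there is none, using $O(\ell)$ queries.

## 3. Clustering from crude samples

A *sample* of a set $Q$ of pairs is an explicit nonnegative weight function $M$, supported on $Q$, such that
$$d_M(x)\le2d_Q(x)\quad\text{for all }x,\qquad\text{and}\qquad\|M\|\ge w(Q)/4.$$
A sample is not required to approximate any cut.

**Lemma 3.** Fix a constant $\gamma\in(0,\frac12]$. Let $Q$ be a known set of pairs with $W=w(Q)>0$. Suppose a procedure returns a sample of any $Q'\subseteq Q$ with $w(Q')>\gamma W$. With $O(\ell)$ calls to it and $O(n\ell)$ further queries, we can find a partition $\mathcal P$ such that:

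1. The pairs of $Q$ between different parts weigh at most $\gamma W$.
2. For every $S$, if all returned samples satisfy $M(\partial S)\le\beta$, then $\operatorname{mv}_{\mathcal P,d_Q}(S)\le\Gamma\ell^2\beta$.

Here $\Gamma\ge1$ depends only on $\gamma$. For rational data, polynomial time suffices if $\ell^2$ is replaced by $\ell^3$.

**Proof.** Put $d=d_Q$ and $\phi=\gamma/(64\ell)$. Suppose we have samples $M_1,\dots,M_t$, initially with $t=0$. Let $H=M_1+\dots+M_t$.

*Algorithm.* Start from the partition $\{V\}$. While some part can be divided into $X,Y$ with $H(X,Y)<\phi\min\{d(X),d(Y)\}$, divide it. Call the result $\mathcal P$. By construction,
$$\operatorname{mv}_{\mathcal P,d}(S)\le H(\partial S)/\phi\qquad\text{for all }S.\tag{1}$$
At each division, charge $\phi d(x)$ to every $x$ on the side with fewer vertices. Each vertex is charged at most $\ell$ times, so
$$H(\text{pairs between parts of }\mathcal P)\le2W\phi\ell=\gamma W/32.\tag{2}$$

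Let $Q'$ be the pairs of $Q$ between parts of $\mathcal P$, and query $w(Q')$. If $w(Q')\le\gamma W$, return $\mathcal P$. Otherwise obtain a sample $M_{t+1}$ of $Q'$ and repeat. By (1), it suffices to show that only $O(\ell)$ samples are taken.

*A random walk for the analysis.* Choose $X_0=x$ with probability $d(x)/(2W)$. At step $s$, move from $x$ to $y\ne x$ with probability $M_s(xy)/(4d(x))$, and otherwise stay. Since $d_{M_s}\le2d$, the walk stays with probability at least $1/2$. Every step is reversible with respect to the law of $X_0$. Step $s$ traverses the pair $xy$ with probability $M_s(xy)/(4W)$.

Consider an iteration that takes a sample $M_{t+1}$, and write $[x]$ for the part of its partition containing $x$. By (2), and because $M_{t+1}$ is supported between parts and has weight at least $\gamma W/4$,
$$\Pr\big([X_0]\ne[X_t]\big)\le\gamma/128,\qquad\Pr\big([X_t]\ne[X_{t+1}]\big)\ge\gamma/16.$$

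Obtain $Y$ from $X_{t+1}$ by one more independent step using $M_{t+1}$. Whatever the past, $Y=X_{t+1}$ with probability at least $1/2$. Hence $\Pr([Y]\ne[X_t])\ge\gamma/32$, and so $\Pr([Y]\ne[X_0])\ge3\gamma/128$. The laws of $(X_0,X_t,X_{t+1})$ and $(X_0,Y,X_{t+1})$ are therefore at total variation distance at least $\gamma/64$.

Given $X_{t+1}$, the variable $Y$ is independent of $X_0$, and by reversibility it has the conditional law of $X_t$. Thus the Kullback–Leibler divergence of the first triple from the second is the conditional mutual information $I(X_0;X_t\mid X_{t+1})$. The Markov property and Pinsker's inequality give
$$I(X_0;X_t)-I(X_0;X_{t+1})=I(X_0;X_t\mid X_{t+1})\ge2(\gamma/64)^2.$$
Mutual information is nonnegative and $I(X_0;X_0)\le\ln n$. So there are $O(\ell)$ iterations.

*Polynomial time.* The deterministic polynomial-time algorithm of Leighton and Rao [LR], for product demands, finds a division whose ratio $H(X,Y)/\min\{d(X),d(Y)\}$ is within a factor $O(\ell)$ of the minimum. Divide a part whenever the returned ratio is below $\phi$. This preserves (2) and loses a factor $O(\ell)$ in (1). ∎

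## 4. Simple graphs: proof of Theorem 2

Query all degrees, and let $\delta\ge\lambda$ be the minimum. We may assume $\delta>0$. A cut is *nontrivial* if both sides have at least two vertices.

We maintain a partition of $V$ into *nodes*, initially singletons, with two invariants:

* No nontrivial minimum cut splits a node.
* Every node is a single vertex or contains more than $\delta/10$ vertices.

In the graph obtained by contracting the nodes, let $W$ be the number of edges and $d(x)$ the degree of node $x$. Write $|x|$ for the number of vertices in $x$. Set $\gamma=1/200$ and $R=\lceil10\Gamma\ell^3/\gamma\rceil$.

While $W>nR$, set $u=W/(nR)>1$ and perform the following round.

**Sampling.** Let $Q'$ be a set of node pairs of weight $W'>\gamma W$. Choose a maximal set $F$ of original edges lying in these node pairs such that each node $x$ meets at most $\lfloor2d_{Q'}(x)/u\rfloor$ edges of $F$. Call $x$ *full* if equality holds. Let $M$ give weight $u$ to each edge of $F$, so that $d_M\le2d_{Q'}$.

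A full node satisfies $d_{Q'}(x)\le u(\deg_F(x)+1)/2$. Every unchosen edge has a full end. Since $un=W/R\le W'$,
$$W'\le|F|+u|F|+un/2\le2u|F|+W'/2.$$
Hence $\|M\|\ge W'/4$, and $M$ is a sample. Every nontrivial minimum cut $S$ satisfies $M(\partial S)\le u\delta$.

To construct $F$, process the original vertices in turn. At each one, use (Q3) to find addable edges until none remains. Since $|F|\le2W'/u\le2nR$, this takes $O(nR\ell)$ queries.

**Trimming and shaving.** Apply the polynomial-time version of Lemma 3 to all node pairs, obtaining $\mathcal P$. Call a node *active* if $d(x)\ge\gamma W|x|/n$. The inactive nodes have total degree at most $\gamma W$.

Call an edge *bad* if it joins different parts or has an inactive end. There are at most $2\gamma W$ bad edges. The *core* of a part consists of its active nodes $x$ that meet at most $d(x)/10$ bad edges. Merge each core containing more than $\delta/10$ original vertices into one node. This is a one-pass form of trimming and shaving [KT, Sar, BCMN]; see also [EHZ].

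**The invariants persist.** Only the first needs proof. Fix a nontrivial minimum cut $S$, and in each part designate a side of smaller volume as the minority. By Lemma 3, the minority nodes have total degree at most $\Gamma\ell^3u\delta$. The active minority nodes therefore contain at most
$$\frac{n}{\gamma W}\cdot\Gamma\ell^3u\delta=\frac{\Gamma\ell^3\delta}{\gamma R}\le\frac\delta{10}$$
original vertices in total.

Suppose a minority node $x$ lies in a core. By the second invariant, $x$ is a single vertex. At least $0.9\,d(x)$ of its edges go to active nodes of its own part. Because the graph is simple, at most $\delta/10\le0.1\,d(x)$ of these go to minority nodes. Thus at least $0.8\,d(x)$ edges at $x$ cross $S$. Moving $x$ to the other side leaves both sides nonempty and lowers the cut value, a contradiction. So $S$ splits no core.

**Progress.** A node outside the cores has at least a tenth of its edges bad. These nodes have total degree at most $40\gamma W$.

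A node in an unmerged core is a single vertex. At most a tenth of its edges are bad and at most a tenth stay in its core. The rest go to nodes outside the cores. So the unmerged cores have total degree at most $50\gamma W$.

Every surviving edge is bad or meets one of these two classes of nodes. At most $92\gamma W<W/2$ edges survive.

There are thus $O(\ell)$ rounds, each taking $O(\ell)$ samples, for a total of $O(nR\ell^3)=O(n\ell^6)$ queries. Once $W\le nR$, learn all remaining edges by (Q3). Return the better of a minimum-degree vertex and a minimum cut of the contracted graph, if that graph has at least two nodes. ∎

## 5. Weighted graphs: preparation

### 5.1 Normalization

**Lemma 4.** With $O(n\ell)$ queries, we can do one of the following:

* establish that $\lambda=0$ and find the connected components;
* contract sets that no minimum cut splits, and find $\sigma$ with $0<\sigma\le\lambda$ such that the remaining total weight is at most $n^4\sigma/2$.

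**Proof.** Grow a set $X$ from one vertex. While $c(X)>0$, use (Q2) to find $y\notin X$ with $w(X,y)\ge c(X)/n$, and add it. Some pair joining $y$ to $X$ has weight at least $c(X)/n^2$. If growth stops at $X\ne V$, then $X$ is a component, and we find the other components in the same way.

Otherwise, let $\tau$ be the least positive value $c(X)$ encountered, and put $\sigma=\tau/n^2$. There is a spanning tree all of whose weights are at least $\sigma$, so $\sigma\le\lambda\le\tau$.

While a vertex has degree greater than $n\tau$, use (Q2) to find a pair at it of weight greater than $\tau$, and contract that pair. No minimum cut splits such a pair. At the end the total weight is at most $n^2\tau/2$. ∎

From now on we work in this contracted graph, so $\lambda>0$. The algorithm knows $\sigma$ but not $\lambda$.

### 5.2 Light cuts have short descriptions

Given an ordering of $V$, a *breakpoint* of $S$ is a consecutive pair split by $S$. Trees below may use pairs of weight zero. If a spanning tree has $k$ pairs in $\partial S$, then $S$ has at most $2k$ breakpoints in a preorder of that tree.

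The next lemma combines standard arguments on tree packing and cut counting [Kar] with the reweighting method of Chazelle and Welzl [CW].

**Lemma 5.** Let $B>0$, and let $\mathcal F$ be a nonempty family of sets with $c(S)\le B$. For a distribution on $\mathcal F$, put $\rho(xy)=\Pr(xy\in\partial S)$.

1. A minimum spanning tree $\mathcal T$ for the lengths $\rho$ satisfies $\mathbb E|\mathcal T\cap\partial S|\le2B/\lambda$.
2. For every $\varepsilon>0$, there is a partition of $V$ into at most $1+4B/(\varepsilon\lambda)$ sets, each split with probability at most $\varepsilon$.
3. $|\mathcal F|\le4n^{4B/\lambda}$.
4. If $B\ge\lambda$, there is an ordering of $V$ in which every $S\in\mathcal F$ has $O(\ell B/\lambda)$ breakpoints.

**Proof.** We use two facts. First, $\sum_{xy}w(xy)\rho(xy)=\mathbb E\,c(S)\le B$. Second, the pairs between the parts of a partition into $j\ge2$ parts weigh at least $j\lambda/2$.

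(1) Let $j(r)$ be the number of components formed by the pairs with $\rho\le r$. By Kruskal's algorithm,
$$\rho(\mathcal T)=\int_0^1(j(r)-1)\,dr\le\frac2\lambda\int_0^1w(\{\rho>r\})\,dr\le\frac{2B}\lambda.$$

(2) Place the vertices on a line in preorder of $\mathcal T$, with consecutive vertices at distance $\rho$. The total length is at most $4B/\lambda$. Group the vertices by the intervals $[i\varepsilon,(i+1)\varepsilon)$. A group is split only if one of its consecutive pairs is split, so the union bound applies.

(3) Use the uniform distribution in (1). At least half of $\mathcal F$ has $|\mathcal T\cap\partial S|\le4B/\lambda$. There are at most $n^{4B/\lambda}$ such subsets of $\mathcal T$, and each determines $S$ up to complementation.

(4) Build a forest one pair at a time. Give $S$ weight $2^{k(S)}$, where $k(S)$ counts the forest pairs in $\partial S$, and use the distribution proportional to these weights. When there are $j\ge2$ components, the two facts give a pair between components with $\rho\le2B/(j\lambda)$. Add it.

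The final total weight is at most
$$|\mathcal F|\prod_{j=2}^n\Big(1+\frac{2B}{j\lambda}\Big)\le4n^{6B/\lambda}.$$
Thus every $k(S)$ is $O(\ell B/\lambda)$. Take a preorder of the resulting tree. ∎

### 5.3 Layerings

A *layering* is a sequence of partitions $\mathcal P_1,\dots,\mathcal P_h$ of $V$ with $h\le4\ell$ and $\mathcal P_h=\{V\}$. The partitions need not be nested. The *level* of a pair is the first $i$ for which its ends lie in the same part of $\mathcal P_i$.

Let $d_i(x)$ be the weight of the level-$i$ pairs at $x$, and define
$$U(S)=\sum_{i=1}^h\operatorname{mv}_{\mathcal P_i,d_i}(S).$$
After $O(n\ell)$ queries for these degrees, the entire function $U$ is known.

An *item* is a tuple $(x,i)\in V\times\{1,\dots,h\}$, and its degree is $d(x,i)=d_i(x)$. We regard a level-$i$ pair $xy$ as joining the items $(x,i)$ and $(y,i)$. These items are *neighbors*, even if $w(xy)=0$. Primitives (Q1)–(Q3) apply to an item and any set of its neighbors.

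For each $i$ and $C\in\mathcal P_i$, choose one of $C\cap S$ and $C\setminus S$ with the smaller $d_i$-weight. Let $Z(S)$ consist of the items $(x,i)$ with $x$ in a chosen side. Then $d(Z(S))=U(S)$, and:

> **(★)** If $T$ lies within a part of $\mathcal P_i$, then $S$ splits $T$ if and only if $Z(S)$ splits $T\times\{i\}$.

In particular, $\partial S$ consists exactly of the pairs joining an item in $Z(S)$ to an item outside it. Hence
$$c(S)\le U(S)\qquad\text{for all }S.\tag{3}$$

Call the layering *$B$-good* if $U(S)\le B$ for every minimum cut $S$.

## 6. The weighted sampler

**Lemma 6.** Suppose we are given a layering, numbers $B>0$ and $0<\varepsilon\le1/(5\ell)$, and a set $Q$ of pairs with $w(Q)>0$. With $O(n\ell^2/\varepsilon^2)$ queries we can find a sample $M$ of $Q$. If the layering is $B$-good, then every minimum cut $S$ satisfies
$$M(\partial S)\le2\lambda+13\varepsilon B.$$

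The algorithm walks among the items. To leave an item $p$, it finds a set $T$ of neighbors that has substantial weight and that few candidate cuts split. It then creates a virtual arc from $p$ to a member of $T$. If this arc crosses a cut that does not split $T$, the whole star from $p$ to $T$ crosses that cut and pays for the arc.

This controls only the arcs that leave $Z(S)$. To control the entering arcs too, we keep only directed cycles.

### The algorithm

Put
$$W=w(Q),\qquad N=4n\ell,\qquad R=\varepsilon^{-2},\qquad u=\frac{W}{4NR}.$$
There are at most $N$ items. Write $d_Q(p)\le d(p)$ for the weight of the pairs of $Q$ at item $p$. Define
$$A=\{p:d_Q(p)\ge Ru\},\qquad\mathcal Z=\{Z(S)\cap A:\ S\subseteq V,\ U(S)\le B\}.$$
The family $\mathcal Z$ is known to the algorithm. Each member has at most $B/(Ru)$ items. Since $\log_2(N+1)\le5\ell\le1/\varepsilon$,
$$\log_2|\mathcal Z|\le\frac{B}{Ru}\log_2(N+1)\le\frac{\varepsilon B}{u}.\tag{4}$$

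For each $Z\in\mathcal Z$, keep counters $a(Z)$ and $s(Z)$, initially zero, and put
$$\omega(Z)=2^{s(Z)}(1+\varepsilon)^{-a(Z)}.$$

Initially $M=0$, the items of $A$ are *live*, and the pairs of $Q$ with both ends in $A$ are *available*. We maintain a simple directed path of live items, initially empty.

While there is a live item, perform the following iteration. If the path is empty, start it at any live item. Let $p$ be its last item.

1. **Trim.** If the available pairs at $p$ weigh less than $Ru$, make them unavailable and declare $p$ no longer live. Remove $p$ from the path, and discard the path arc entering it, if there is one. End the iteration.

2. **Choose a piece.** Consider the distribution on $\{Z\in\mathcal Z:p\in Z\}$ proportional to $\omega$. Partition the available neighbors of $p$ into the fewest possible *pieces*, each split by $Z$ with probability at most $\varepsilon$. If no $Z$ contains $p$, use one piece. This partition requires no queries. By (Q2), find a piece $T$ for which $w(p,T)$ is at least the average.

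3. **Check for a heavy pair.** List the available neighbors with those in $T$ first. By (Q3), find the shortest prefix $J$ with $w(p,J)\ge u$. Let $q$ be its last item. If $w(pq)>u$, call $pq$ *heavy*, add it to $M$ with its true weight, make it unavailable, and end the iteration.

4. **Create an arc.** Now $u\le w(p,J)\le2u$. Let $t\in T$ be the first item of the list. Create the arc $p\to t$, whose *witness* is the set of pairs from $p$ to $T\cap J$. Make all pairs from $p$ to $J$ unavailable. For every $Z\in\mathcal Z$ containing $p$, increment $a(Z)$, and also increment $s(Z)$ if $Z$ splits $T$.

5. **Extend or close.** If $t$ is not on the path, append it. Otherwise the new arc closes a directed cycle. Add weight $u$ to $M$ on every pair of that cycle, and shorten the path so that it ends at $t$.

Both ends of an available pair are live, so the path always consists of live items.

### Proof of Lemma 6

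**Queries.** At most $N$ iterations trim. Every other iteration removes at least $u$ available weight, so there are at most $W/u=4NR$ of them. Each iteration uses $O(\ell)$ queries. The total is $O(NR\ell)=O(n\ell^2/\varepsilon^2)$.

**$M$ is a sample.** It is supported on $Q$. Suppose the heavy pairs at an item $p$ weigh $h_p$, and $m_p$ arcs are created out of $p$. Each such arc removes at least $u$ available weight at $p$, so $h_p+um_p\le d_Q(p)$. The retained cycles enter and leave $p$ equally often. Thus the degree of $p$ in $M$ is at most $h_p+2um_p\le2d_Q(p)$. Summing over the items of a vertex gives the degree condition.

Let $W_h$ be the total weight of the heavy pairs and $m$ the number of arcs created. Restricting to $A$ and trimming together remove weight at most $NRu=W/4$. No pair is available at the end, so $W_h+2um\ge3W/4$. At most $N$ arcs are discarded, and all others end up in cycles. Therefore
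$$\|M\|\ge W_h+u(m-N)\ge\frac{3W}8-\frac W{4R}\ge\frac W4.$$

**Witnesses have substantial weight.** For each $Z\in\mathcal Z$, fix a set $S_Z$ with $U(S_Z)\le B$ and $Z=Z(S_Z)\cap A$. By (3), $c(S_Z)\le B$.

The available neighbors of $p=(x,i)$ all lie in $A$, at level $i$, and in the part of $\mathcal P_i$ containing $x$. By (★), $Z$ splits a set of them exactly when $S_Z$ splits the corresponding vertices. Lemma 5(2) therefore shows that step 2 uses at most
$$P=1+\frac{4B}{\varepsilon\lambda}$$
pieces. Hence $w(p,T)\ge Ru/P$.

Both $T$ and $J$ are prefixes of the same list, so $T\cap J$ is one of them. Every witness thus has weight at least
$$\min\{u,\,Ru/P\}\ge u/\Lambda,\qquad\text{where }\Lambda=1+4\varepsilon B/\lambda.\tag{5}$$

**Few chosen pieces are split.** In step 4, the total $\omega$-weight of the sets containing $p$ is multiplied by
$$\frac{1+\Pr(Z\text{ splits }T)}{1+\varepsilon}\le1.$$
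This holds whichever piece the oracle's answers lead us to. The other weights do not change. Hence $\omega(Z)\le|\mathcal Z|$ for every $Z$ at the end.

Also $u\,a(Z)=\sum_{p\in Z}um_p\le d(Z)\le B$. Taking logarithms and using (4), we get
$$u\,s(Z)\le u\log_2|\mathcal Z|+u\,a(Z)\log_2(1+\varepsilon)\le\tfrac52\varepsilon B.\tag{6}$$

**Minimum cuts are light in $M$.** Suppose the layering is $B$-good, and let $S$ be a minimum cut. Then $Z=Z(S)\cap A$ belongs to $\mathcal Z$. Every arc has both ends in $A$, so it crosses $S$ exactly when it enters or leaves $Z$.

Consider an arc $p\to t$ leaving $Z$, with chosen piece $T$. If $Z$ splits $T$, the arc is counted by $s(Z)$. Otherwise $T\cap Z=\emptyset$, so the entire witness lies in $\partial S$. Let $g$ count the leaving arcs of this second kind, and let $h_S$ be the weight of the heavy pairs in $\partial S$.

Witnesses and heavy pairs become unavailable when used, so they are pairwise disjoint. By (5),
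$$h_S+gu/\Lambda\le c(S)=\lambda.$$
Every retained cycle enters and leaves $Z$ equally often. Using (6),
$$M(\partial S)\le h_S+2u\big(g+s(Z)\big)\le2\Lambda\lambda+5\varepsilon B=2\lambda+13\varepsilon B.\qquad∎$$

## 7. Improving a layering

Let $\Gamma$ be the constant of Lemma 3 for $\gamma=1/2$, and set $K=4\Gamma\ell^3$.

**Lemma 7.** Given any layering and any $B>0$, we can construct a new layering with $O(n\ell^{10})$ queries. If the old layering is $B$-good and $B\ge8K\lambda$, then the new one is $(B/2)$-good.

**Proof.** Throughout, use the sampler of Lemma 6 with the old layering, the given $B$, and $\varepsilon=1/(52K)$. Each sample costs $O(n\ell^8)$ queries.

Let $Q_1$ be the set of all pairs. While $w(Q_i)>\sigma$, apply Lemma 3 to $Q_i$ with $\gamma=1/2$. Call the resulting partition $\mathcal P'_i$, and let $Q_{i+1}$ be the pairs of $Q_i$ between its parts. When $w(Q_i)\le\sigma$, set $\mathcal P'_i=\{V\}$ and stop.

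Since $w(Q_i)\le n^4\sigma/2^i$, there are at most $4\ell$ partitions. We take $O(\ell^2)$ samples, which gives the query bound.

Now suppose the old layering is $B$-good. Let $S$ be a minimum cut and put $\beta=2\lambda+13\varepsilon B$. The pairs of new level $i$ belong to $Q_i$, so their degrees are at most $d_{Q_i}$. By Lemmas 3 and 6, each level but the last contributes at most $\Gamma\ell^2\beta$ to the new function $U'(S)$. The last level contributes at most $\sigma\le\beta$. Hence
$$U'(S)\le K\beta=2K\lambda+B/4,$$
which is at most $B/2$ when $B\ge8K\lambda$. ∎

## 8. From a good layering to exact minimum cuts

A cut $S$ *two-respects* a spanning tree $\mathcal T$ if $|\mathcal T\cap\partial S|\le2$.

**Lemma 8.** Given $B\le8K\lambda$ and a $B$-good layering, we can find $O(\ell)$ spanning trees, using $O(n\ell^9)$ queries, such that every minimum cut two-respects one of them.

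**Proof.** Put $\kappa=8K$, and let $\mathcal F$ be the known family of cuts with $U(S)\le B$. It contains every minimum cut, and (3) gives $B\ge\lambda$. Choose an ordering of $V$ minimizing the maximum number $k$ of breakpoints of a member of $\mathcal F$. By (3) and Lemma 5(4), $1\le k=O(\kappa\ell)$.

For each item $p$ with $d(p)>0$, list its neighbors in this order and put $\theta_p=d(p)/(10\kappa k)$. Repeatedly remove the shortest prefix of weight at least $\theta_p$. Make its last element one *block* and its other elements, if any, another. Any remainder at the end is a final block.

This gives $O(\kappa k)$ consecutive blocks, each a singleton or of weight less than $\theta_p$. Query their weights. Over all items the cost is $O(n\ell\cdot\kappa k\cdot\ell)=O(n\ell^9)$.

For $S\in\mathcal F$, define the known quantity
$$\hat c(S)=\sum_{p\in Z(S)}\ \sum_{\substack{T\text{ a block of }p\\T\cap Z(S)=\emptyset}}w(p,T).$$
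By (★), this counts the weight of $\partial S$, except for pairs in split blocks. An item has at most $k$ split blocks, because they span distinct breakpoints. None of them is a singleton. Therefore
$$0\le c(S)-\hat c(S)\le\sum_{p\in Z(S)}\frac{d(p)}{10\kappa}\le\frac B{10\kappa}\le\frac\lambda{10}.$$

It follows that $\hat\lambda=\min_{S\in\mathcal F}\hat c(S)$ lies in $[0.9\lambda,\lambda]$. The known family
$$\mathcal N=\{S\in\mathcal F:\hat c(S)\le10\hat\lambda/9\}$$
contains every minimum cut, and all its members have value less than $5\lambda/4$. By Lemma 5(3), $|\mathcal N|\le4n^5$.

Apply Lemma 5(1) to the uniform distribution on $\mathcal N$. The tree requires no queries and is crossed at most $5/2$ times on average. By Markov's inequality, at least a sixth of $\mathcal N$ two-respects it. Remove those cuts and repeat. After $O(\ell)$ trees no cut remains. ∎

The next lemma is known [MN, GMW, Lee]. We prove it for completeness.

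**Lemma 9.** Given any spanning tree $\mathcal T$ on $V$, we can use $O(n\ell^2)$ queries to list cuts with their exact values. Up to complementation, the list includes every minimum cut that two-respects $\mathcal T$.

**Proof.** *Searching two chains.* Let $F_1\subseteq\dots\subseteq F_r$ and $F'_1\subseteq\dots\subseteq F'_s$, with $r,s\le n$, and put $f(i,j)=c(F_i\cup F'_j)$. Assume $F_r\cap F'_s=\emptyset$. Submodularity of $c$ gives
$$f(i,j)+f(i',j')\le f(i,j')+f(i',j)\qquad(i\le i',\ j\le j').$$
Hence the positions of the leftmost row minima are nondecreasing, as are those of the rightmost row minima. Scanning the middle row and recursing finds both with $O((r+s)\ell)$ queries. Do the same for the columns.

The inequality also shows that the global minimizers of $f$ are closed under coordinatewise minimum and maximum. Consequently, $(i,j)$ is a global minimizer exactly when row $i$ and column $j$ each contain one, and $j$ lies between the leftmost and rightmost minima of row $i$. For sufficiency, take a minimizer $(i',j)$. If $i'\ge i$, take its minimum with the rightmost minimizer of row $i$. Otherwise take its maximum with the leftmost one. Thus we learn all minimizers of $f$.

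*Reducing to chains.* Root $\mathcal T$, and let $D_a$ be the set of descendants of a nonroot vertex $a$, including $a$. Query all $c(D_a)$. The other two-respecting cuts are the sets $D_a\triangle D_b$ with $a\ne b$, up to complementation.

Call $(X,X')$ a *rectangle* if each of these sets of nonroot vertices lies on a root-to-leaf path, and one of the following holds:

* Every vertex of $X$ is incomparable with every vertex of $X'$. Then use the chains $\{D_a\}_{a\in X}$ and $\{D_b\}_{b\in X'}$.
* Every vertex of $X$ is a proper ancestor of every vertex of $X'$. Then use the chains $\{V\setminus D_a\}_{a\in X}$ and $\{D_b\}_{b\in X'}$.

In both cases the chain search finds all lightest cuts $D_a\triangle D_b$ in the rectangle. It remains to cover the pairs $\{a,b\}$ that give minimum cuts by rectangles with $\sum(|X|+|X'|)=O(n\ell)$.

Take a heavy-path decomposition of the nonroot vertices, so that every root-to-leaf path meets $O(\ell)$ heavy paths. Cover the pairs on a single heavy path by taking its upper and lower halves as a rectangle and recursing on each half. The total size is $O(n\ell)$.

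For pairs on different heavy paths, let $\nu_a(x)$ be the weight of the pairs of $\partial D_a$ at $x$. Then $\nu_a(V)=2c(D_a)>0$, and
$$\nu_a(Y)=w(Y\cap D_a,V\setminus D_a)+w(Y\setminus D_a,D_a)$$
costs $O(1)$ queries. For $j=1,2,3,4$, use binary search to find the first vertex in preorder at which the cumulative $\nu_a$-weight reaches $j\nu_a(V)/4$. Let $\Pi(a)$ be the set of $O(\ell)$ heavy paths meeting the paths from these four vertices to the root.

If $D_a\triangle D_b$ is a minimum cut, then
$$c(D_a)+c(D_b)-2w(\partial D_a\cap\partial D_b)=\lambda\le c(D_b).$$
So $\nu_a(D_b)\ge w(\partial D_a\cap\partial D_b)\ge\nu_a(V)/4$. Since $D_b$ is an interval in preorder, it contains one of the four vertices. Hence the heavy path of $b$ is in $\Pi(a)$. By symmetry, the heavy path of $a$ is in $\Pi(b)$.

For each unordered pair of distinct heavy paths $\pi,\pi'$, form
$$X=\{a\in\pi:\pi'\in\Pi(a)\},\qquad X'=\{b\in\pi':\pi\in\Pi(b)\}.$$
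These sets have total size $O(n\ell)$. Name the paths so that the top of $\pi'$ is not an ancestor of the top of $\pi$. Each vertex of $X$ is then either an ancestor of all of $\pi'$ or incomparable with all of it. Dividing $X$ accordingly gives at most two rectangles. ∎

## 9. Proof of Theorem 1

Apply Lemma 4, and stop if $\lambda=0$. Put $B_j=n^4\sigma/2^j$ for $0\le j\le4\ell$. The layering $\mathcal L_0$ consisting only of $\{V\}$ is $B_0$-good, since its function $U$ is at most the total weight. For $j<4\ell$, construct $\mathcal L_{j+1}$ from $(\mathcal L_j,B_j)$ by Lemma 7. This takes $O(n\ell^{11})$ queries in all.

Since $B_{4\ell}\le\sigma\le\lambda$, there is a first index $j^*$ with $B_{j^*}<8K\lambda$. By induction, $\mathcal L_{j^*}$ is $B_{j^*}$-good.

The algorithm does not know $j^*$, so it runs the procedure of Lemma 8 on every $(\mathcal L_j,B_j)$. It abandons a run if the family $\mathcal F$ is empty, or if the run exceeds that lemma's bound on queries or on trees. It then applies Lemma 9 to every tree obtained. These steps take $O(n\ell^{10})$ queries.

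Every listed cut comes with its exact value, whichever run produced it. The run for $j^*$ is not abandoned, and its trees yield every minimum cut. The listed cuts of least value are therefore exactly the minimum cuts, up to complementation. Undoing the contractions completes the proof. ∎

**Remaining questions.** We have not optimized the logarithmic factors, and it remains open whether $O(n)$ deterministic queries suffice. Our weighted algorithm maintains exponentially large set families. We do not know whether its query bound can be achieved in polynomial time.
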